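\documentclass{amsart}
\usepackage{enumerate,amssymb,amsmath}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\Pl}{{\mathfrak Q}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Almost All Tame Galois Groups]{Mild Pro-$p$-Groups and the Cohomological Dimension of Almost All Tame Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11R32, 11R34, 11R45, 20E18}
\begin{abstract}
Let $K$ be a number field and $p$ an odd prime. For each fixed $d\ge d_0(K,p)$, we prove that the Galois group of the maximal $p$-extension of $K$ unramified outside $S$ has cohomological dimension $2$ for $100\%$ of the sets $S$ of $d$ primes of norm $\equiv1$ mod $p$, ordered by the product of their norms. In fact the complement of $S$ in the spectrum of the ring of integers is a $K(\pi,1)$ for $p$. Over $\Q$ this includes almost all of the sets whose linking numbers vanish, which form a positive proportion. The proof finds a mild group over a large $p$-extension of $K$ that depends on $S$.
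\end{abstract}
\maketitle

\section{Introduction}
In this paper we show that cohomological dimension $2$, first obtained by Labute \cite{La} for specially chosen sets of tame primes, holds for almost all such sets of any fixed large size.

Let $K$ be a number field and let $p$ be an odd prime. A prime of $K$ is \emph{tame} if its norm is $\equiv1$ mod $p$. Let $G_S(K)$ be the Galois group of the maximal $p$-extension $K_S(p)$ of $K$ unramified outside $S$. Let $\mathcal S_d(X)$ be the collection of sets $S$ of $d$ tame primes with $\prod_{q\in S}Nq\le X$. A property holds for \emph{almost all} sets of $d$ tame primes if the proportion of $\mathcal S_d(X)$ on which it holds tends to $1$ as $X\to\infty$.
\medskip

\begin{theorem}\label{main1}
There is an integer $d_0=d_0(K,p)$ with the following property. Let $d\ge d_0$ and let $S_0$ be a finite set of tame primes. Then, for almost all sets $S$ of $d$ tame primes, $\Spec(\mathcal O_K)\setminus(S_0\cup S)$ is a $K(\pi,1)$ for $p$ and $G_{S_0\cup S}(K)$ has cohomological dimension $2$.
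\end{theorem}
\medskip

The density is exactly $1$ although $d$ is fixed. With $d$ fixed, the linking numbers of $S$ are degenerate for a positive proportion of the sets $S$, so a criterion that requires nondegenerate linking numbers cannot give this result. The next theorem includes the extreme case.
\medskip

\begin{theorem}\label{main2}
Let $d\ge d_0(\Q,p)$. For almost all sets $S$ of $d$ primes $\equiv1$ mod $p$, the group $G_S(\Q)$ is a duality group of dimension $2$, and $\Q_S(p)$ realizes the maximal $p$-extension of $\Q_q$ for every $q\in S$. The same holds for almost all of those $S$ in which each prime is a $p$-th power modulo every other one. These have density $p^{-d(d-1)}$, and for them the cup-product on $H^1(G_S(\Q),\F_p)$ is zero.
\end{theorem}
\medskip

The work of Golod, Shafarevich and Koch \cite{Ko} shows that $G_S(K)$ is finitely presented, and infinite when $S$ is large. Labute \cite{La} used mild groups to give the first tame examples of cohomological dimension $2$, and Labute and Min\'a\v c \cite{LM} treated $p=2$. Schmidt \cite{S1,S2} proved that any set can be enlarged to one with the $K(\pi,1)$-property. Feuerpfeil, Hamza and Lim \cite{FHL} have recently shown that, over $\Q$, adding two well-chosen primes to a set of at least two gives cohomological dimension $2$. All these results choose primes with prescribed residue symbols. Bush and Labute \cite{BL} studied the mildness of four-generator groups, and Boston and Ellenberg \cite{BE} proposed a conjectural distribution for $G_S(\Q)$ with $|S|$ fixed. One difficulty in proving statistical results is that the deeper terms of the relators involve the linking of a prime with its own conjugates, as in \cite{FIMR}, to which the Chebotarev theorem does not apply.

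Our proof needs no information about this self-linking. Using the cutting method of Hajir, Maire and Ramakrishna \cite{HMR}, we construct a large $p$-extension $L/K$ in which many primes of $S$ split completely. A fixed point argument reduces the cup-product criterion over $L$ to rough lower bounds for the ranks of a bounded number of random maps. These bounds fail with probability $O(1/[L:K])$. The resulting $d_0$ is very large. We do not treat $p=2$, and we do not decide whether every infinite tame group $G_S(\Q)$ has cohomological dimension $2$.

\section{Modules over Finite $p$-Groups}
Let $Q$ be a $p$-group of order $n$ and let $\Lambda=\F_p[Q]$. The first lemma combines a tangent space argument going back to Flanders \cite{Fl} with a special case of the going-down theorem for fixed points \cite{RY}.

\begin{lemma}\label{generic}
Let $\Phi:C\times W\to Y$ be an equivariant bilinear map of $\Lambda$-modules, with $C$ and $W$ finite. Suppose that $\Phi(\cdot,w)$ has rank at least $\dim W$ for every non-zero $w\in W^Q$. Then $\Phi(v,\cdot)$ is injective on $W\otimes\bar\F_p$ for all $v$ in a dense open subset of $C\otimes\bar\F_p$.
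\end{lemma}
\begin{proof}
Let $R$ be the symmetric algebra of $C^*$ and let $t\in C\otimes R$ be the tautological element, which is $Q$-invariant. If the conclusion fails, the kernel of $\Phi(t,\cdot)$ on $W\otimes R$ is non-zero. It is stable under the $p$-group $Q$, so it contains an invariant $w(t)\ne0$. Differentiating $\Phi(t,w(t))=0$ in the direction $v\in C$ gives
$$
\Phi(v,w(t))=-\Phi(t,\partial_vw(t)).
$$
Thus the image of $\Phi(\cdot,w(t))$ lies in that of $\Phi(t,\cdot)$, and all minors of $\Phi(\cdot,w(t))$ of order $\dim W$ vanish.

Choose a basis $t_1<t_2<\cdots$ of $C^*$ such that $gt_i-t_i$ is a combination of smaller basis elements for all $g\in Q$, and order the monomials lexicographically. The coefficient $w\in W$ of the largest monomial in $w(t)$ is then invariant. The minors are homogeneous in $w(t)$, so taking leading coefficients shows that they also vanish for $w$. This contradicts the hypothesis.
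\end{proof}

\begin{lemma}\label{one}
Let $0<\eta\le1$ and $s=\lceil\log_2(2/\eta)\rceil$. Let $e$ be an element of a finite $\Lambda$-module with $\dim\Lambda e\ge\eta n$, and let $x$ be a random element whose law is invariant under translation by $\Lambda e$. Then $\dim\Lambda x\ge\eta n/(4s)$ with probability at least $1-2/(\eta n)$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of $g\in Q$ with $\dim\Lambda(g-1)e<\eta n/(2s)$. Suppose $|\Omega|\ge2/\eta$. Choosing elements of $\Omega$ successively outside the subgroup generated by the previous ones, we find at most $s$ elements $g_i\in\Omega$ generating a subgroup $H$ of order at least $2/\eta$. Then $\Lambda e/\sum\Lambda(g_i-1)e$ is a quotient of $\F_p[Q/H]$, which gives $\dim\Lambda e<\eta n$. Hence $|\Omega|<2/\eta$.

If $x+ge$ and $x+he$ both generate submodules of dimension $<\eta n/(4s)$, then $h^{-1}g\in\Omega$. So for each $x$ this happens for fewer than $2/\eta$ of the $n$ translates $x+ge$. The lemma follows by averaging.
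\end{proof}

\begin{corollary}\label{many}
Given $\gamma\ge1$ and $0<\eta\le1$, there is an integer $\kappa$, independent of $Q$, with the following property. Let $P$ be a $\Lambda$-module of dimension at most $\gamma n$ and $P_0$ a submodule with at most $\gamma$ generators. Let $x_1,\ldots,x_\kappa\in P$ be independent random elements whose laws are invariant under translation by $P_0$. Then, with probability $1-O_{\gamma,\eta}(1/n)$, the image of $P_0$ in $P/\sum\Lambda x_i$ has dimension at most $\eta n$.
\end{corollary}
\begin{proof}
Divide by the $\Lambda x_i$ one at a time. As long as the image of $P_0$ has dimension $>\eta n$, one of its generators spans a submodule of dimension at least $\eta n/\gamma$. By Lemma~\ref{one}, the next step lowers the dimension by a fixed multiple of $n$ with probability $1-O(1/n)$. This can happen only a bounded number of times.
\end{proof}

\section{Mild Groups and Aspherical Sets}
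Cohomology has coefficients in $\F_p$ unless others are indicated. We need the cup-product criterion of Labute and Schmidt with an extension of scalars. Here \emph{mild} refers to the Zassenhaus filtration.

\begin{proposition}\label{cup}
Let $G$ be a finitely presented pro-$p$-group with $H^2(G)\ne0$, and let $\F$ be a finite extension of $\F_p$. Suppose that a subspace $U$ of $H^1(G,\F)$ satisfies $U\cup U=0$ and $U\cup H^1(G,\F)=H^2(G,\F)$. Then $G$ is mild and has cohomological dimension $2$.
\end{proposition}
\begin{proof}
The quadratic parts of a minimal system of relators are given by the dual of the cup-product. Over $\F$, use variables dual to a basis of $H^1(G,\F)$ that extends a basis of $U$. Call those belonging to $U$ large and the others small, and order monomials by degree and then lexicographically. By hypothesis no product of two large variables occurs, and the relators have independent projections on the span of the monomials $XY$ with $X$ large and $Y$ small. After linear elimination their leading monomials are therefore distinct monomials of this form. These have no overlaps, so the sequence is strongly free by Anick's criterion \cite{An}. Strong freeness is a condition on the Poincar\'e series of the quotient algebra, so it also holds over $\F_p$. A group with such a presentation has cohomological dimension $2$ (cf.\ \cite{Fo}, \cite{Ga}).
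\end{proof}

Let $L$ be a number field with $r_L$ archimedean places. Put $\delta=1$ if $\mu_p\subset L$ and $\delta=0$ otherwise. For finite sets $T,\Sigma$ of primes, put $H(\Sigma)=H^1(G_\Sigma(L))$ and
$$
V^T_\Sigma=V^T_\Sigma(L)=\{\alpha\in L^\times: p\mid{\rm ord}_\q\alpha\text{ for }\q\notin T,\ \alpha\in L_\q^{\times p}\text{ for }\q\in\Sigma\}/L^{\times p}.
$$
Empty indices are omitted. We write $(v,\alpha)_\q\in\F_p$ for the local pairing of a character $v$ with $\alpha\in L_\q^\times$.

A scheme is a $K(\pi,1)$ for $p$ if its \'etale cohomology with coefficients in $\F_p$ is that of its pro-$p$ fundamental group. We call a non-empty finite set $\Sigma$ of tame primes \emph{aspherical} if $G_\Sigma(L)\ne1$ and $X_\Sigma=\Spec(\mathcal O_L)\setminus\Sigma$ is a $K(\pi,1)$ for $p$.

Let $\Sigma,\Sigma'$ be disjoint finite sets of tame primes with $\Sigma\ne\emptyset$. We use four facts. The first three are in \cite{S1}, \S\S2--3 and Theorem 4, and the last is class field theory.
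\begin{enumerate}[{\rm(F1)}]
\item We have $H^i(X_\Sigma)=0$ for $i\ge3$, and
\begin{align*}
\dim H(\Sigma)&=|\Sigma|+\dim V_\Sigma+1-\delta-r_L,\\
\dim H^2(X_\Sigma)&=|\Sigma|+\dim V_\Sigma-\delta.
\end{align*}
The map $H^2(G_\Sigma(L))\to H^2(X_\Sigma)$ is injective, and the kernel of the map $H^2(X_\Sigma)\to\bigoplus_{\q\in\Sigma}H^2(L_\q)$ is dual to $V_\Sigma$.
\item A connected finite \'etale Galois $p$-covering of $X_\Sigma$ is a $K(\pi,1)$ for $p$ if and only if $X_\Sigma$ is.
\item If $\Sigma$ is aspherical and no prime of $\Sigma'$ splits completely in $L_\Sigma(p)$, then $\Sigma\cup\Sigma'$ is aspherical.
\item The image of $H(\Sigma\cup\Sigma')$ in $\bigoplus_{\q\in\Sigma'}H^1(L_\q)$ is the annihilator of $V^{\Sigma'}_\Sigma$.
\end{enumerate}

\section{Completely Split Primes}
Let $A$ be a finite set of tame primes of $K$. Let $L/K$ be a Galois $p$-extension unramified outside $A$, with group $Q$ of order $n\ge96$, and fix $0<\eps\le1/96$. A set of primes of $K$ also stands for the set of primes of $L$ above it. The spaces $H(\cdot)$ and $V$ refer to $L$ unless $K$ is indicated.

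If $T$ is a finite set containing $A$ and the primes above $p\infty$, let $K_T$ be the maximal extension of $K$ unramified outside $T$. For an intermediate field $E$ put $\Gamma_E=\Gal(K_T/E)$. Thus $H^1(\Gamma_L,\mu_p)=V^T$.

\begin{definition}
Let $C$ be a finite set of tame primes outside $T$ which split completely in $L$. We say that $C$ \emph{controls} $T$ if the following holds. Let $\alpha\in V^T(K)$ be such that the primes of $C$ split completely in $F=K(\mu_p,\sqrt[p]\alpha)$, and choose any prime of $F$ above each of them. Then the characters in $H^1(\Gamma_{LF})$ which vanish on all decomposition groups above the chosen primes form a space of dimension at most $\eps n$.
\end{definition}

Taking $\alpha=1$ and using Kummer theory, we see that this implies $\dim V^T_C\le\eps n$.

\begin{theorem}\label{crit}
Let $B_1,B_2$ be disjoint non-empty finite sets of tame primes outside $A$ which split completely in $L$. Put $B=B_1\cup B_2$ and let $T$ consist of $A$, $B_1$ and the primes above $p\infty$. Suppose that
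\begin{enumerate}[{\rm(a)}]
\item there is $u\in H(\emptyset)^Q$ whose localizations are zero above $B_1$ and non-zero above $B_2$;
\item $\dim V^T_{B_1}\le\eps n$;
\item the map $H(B_1)\to\F_p^n$, $v\mapsto((v,z)_\q)_{\q|q}$, has rank at least $n/16$ whenever $q\in B_1$ and $z\in K_q^\times\setminus K_q^{\times p}$, or $q\in B_2$ and $z$ is a uniformizer;
\item $p$ divides $|B_2|$, and every subset of $B_2$ with $|B_2|/p$ elements controls $T$.
\end{enumerate}
Then $G_B(L)$ is mild and $B$ is aspherical over $L$.
\end{theorem}
\begin{proof}
Consider the $Q$-module
$$
\mathcal C=\{v\in H(B_1): u\cup v=0\text{ in }H^2(G_{B_1}(L))\}.
$$
Since $u$ vanishes locally above $B_1$, (F1) and (b) show that $\mathcal C$ has codimension at most $\eps n$ in $H(B_1)$. We will apply Proposition~\ref{cup} to the plane spanned by $u$ and a generic element of $\mathcal C$. This requires two applications of Lemma~\ref{generic}.
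\medskip

\noindent\emph{The first pairing.} Let $W_1=V^T_{B_2}/V^T_B$, which has dimension at most $\eps n$ by (d). Define $\Phi_1$ on $\mathcal C\times W_1$ by $\Phi_1(v,\beta)=((v,\beta)_\q)_\q$, where $\q$ runs over the primes above $B_1$. Localization embeds $W_1$ in $\bigoplus_\q L_\q^\times/L_\q^{\times p}$, whose invariants are $\bigoplus_{q\in B_1}K_q^\times/K_q^{\times p}$. By (c), for a non-zero invariant $\beta$ the rank of $\Phi_1(\cdot,\beta)$ is at least $n/16-\eps n\ge\dim W_1$. So Lemma~\ref{generic} applies to $\Phi_1$.
\medskip

\noindent\emph{The second pairing.} We write $\mu_p$ additively and put $M(1)=M\otimes\mu_p$. Let $J$ be the $\Gamma_K$-module of locally constant $\mu_p$-valued functions on the set of places of $K_T$ above $B_2$, and let $I=J/\mu_p$. For a finite $\F_p[\Gamma_L]$-module $M$, Shapiro's lemma gives an exact sequence
\begin{equation}\label{seq}
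\bigoplus_\q H^0(L_\q,M(1))\to H^0(\Gamma_L,I\otimes M)\to H^1(\Gamma_L,M(1))\to\bigoplus_\q H^1(L_\q,M(1)),
\end{equation}
where $\q$ runs over the primes above $B_2$.

Let $M_u$ have basis $e_0,e_1$, with $ge_0=e_0+u(g)e_1$ and $ge_1=e_1$. Take the elements $w\otimes e_0+w_1\otimes e_1$ of $H^0(\Gamma_L,I\otimes M_u)$ whose class in $H^1(\Gamma_L,M_u(1))$ is trivial above $B_1$, and let $W_2\subset H^0(\Gamma_L,I)$ be the set of their components $w$. It is a $Q$-submodule because $u$ is invariant. By (a), the first term of \eqref{seq} has no $e_0$-component, so $w$ depends only on the class in $H^1$. Since $M_u$ splits locally above $B_1$, we obtain
$$
\dim W_2\le2\dim V^T_{B_1}\le2\eps n.
$$
Let $\Phi_2:\mathcal C\times W_2\to H^1(\Gamma_L,I)$ be the cup-product. We claim that $v\mapsto v\cup w$ has rank at least $2\eps n$ on $\mathcal C$ for every non-zero $w\in H^0(\Gamma_K,I)$, so that Lemma~\ref{generic} applies to $\Phi_2$.

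Represent $w$ by a non-constant function $b\in J$. Then $g\mapsto gb-b\in\mu_p$ is the Kummer cocycle of a root $\sqrt[p]\alpha$ with $\alpha\in V^T(K)$. Put $F=K(\mu_p,\sqrt[p]\alpha)$ and $E=LF$. Evaluating $gb-b$ at a place fixed by $g$ shows that the primes of $B_2$ split completely in $F$. As $b$ is fixed by $\Gamma_F$, it is a function on the primes of $F$ above $B_2$. Let $\mathfrak B_c$ be the set of those at which it takes the value $c$.

If $v\in H(B_1)$ and $v\cup w=0$, there is $f\in J$ with
$$
gf-f=v(g)b+\theta(g),\qquad\theta(g)\in\mu_p\quad(g\in\Gamma_L).
$$
The restriction of $\theta$ to $\Gamma_E$ is a character, and the pairs $(v,\theta|_{\Gamma_E})$ obtained in this way form a vector space. If $g\in\Gamma_E$ fixes a place $\Pl$ above $B_2$, evaluation at $\Pl$ gives $\theta(g)+v(g)b(\Pl)=0$. Hence
\begin{equation}\label{split}
\text{the character $\theta+vc$ of $\Gamma_E$ vanishes locally above $\mathfrak B_c$.}
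\end{equation}

Suppose first that $\alpha\notin K^{\times p}$. Then $g\mapsto gb-b$ maps $\Gamma_{K(\mu_p)}$ onto $\mu_p$, so each $\mathfrak B_c$ contains a prime above every prime of $B_2$. Applying \eqref{split} and (d) to two values of $c$, we find that $v|_{\Gamma_E}$ lies in a space of dimension at most $2\eps n$. As $[E:L]$ divides $p(p-1)$, the kernel of $v\mapsto v\cup w$ has dimension at most $2\eps n+1$. By (c) we have $\dim\mathcal C\ge n/16-\eps n\ge4\eps n+1$, which gives the claim.

Suppose next that $\alpha\in K^{\times p}$, so that $F=K(\mu_p)$. Some $\mathfrak B_c$ contains primes above at least $|B_2|/p$ different primes of $B_2$. By \eqref{split} and (d), on a subspace of codimension at most $\eps n$ in the kernel we can arrange that $\theta+vc=0$ on $\Gamma_E$. Since $b$ is not constant, it takes a value $c'\ne c$ at some prime of $F$, lying above $q\in B_2$ say. For $v$ in this subspace, \eqref{split} for $c'$ shows that $v$ vanishes locally above that prime. As $L\cap F=K$, it vanishes at every prime of $L$ above $q$. By (c), the kernel therefore has codimension at least $n/16-\eps n$ in $H(B_1)$. The rank on $\mathcal C$ is at least $n/16-2\eps n\ge2\eps n$, and the claim is proved.
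\medskip

\noindent\emph{A Selmer group.} By (c) and the transitivity of $Q$, localization at each prime above $B_1$ is non-zero on $\mathcal C$. We can thus choose a finite field $\F$ and $u'\in\mathcal C\otimes\F$ such that $u'$ is non-zero at every prime above $B_1$, and $\Phi_i(u',\cdot)$ is injective on $W_i\otimes\F$ for $i=1,2$. Let $M=\F e_0\oplus\F e_1\oplus\F e_2$, with $e_1,e_2$ fixed and
$$
ge_0=e_0+u(g)e_1+u'(g)e_2.
$$
Put $G=G_B(L)$. Then $H^1(G,M^*)$ consists of the classes in $H^1(L,M^*)$ which are unramified outside $B$. Its dual Selmer group $\Sel\subset H^1(\Gamma_L,M(1))$ consists of the classes which are trivial above $B$ and orthogonal to the unramified classes elsewhere. We show that
\begin{equation}\label{sel}
\dim_\F\Sel\le2\dim V_B.
\end{equation}

By \eqref{seq}, any $\xi\in\Sel$ lifts to an invariant $w\otimes e_0+w_1\otimes e_1+w_2\otimes e_2$ of $I\otimes M$. Reduction modulo $e_2$ gives $w\in W_2\otimes\F$, and the $e_2$-component gives $u'\cup w=0$. Hence $w=0$, and $\xi$ is the image of $\beta e_1+\beta'e_2$ with $\beta,\beta'\in V^T_{B_2}\otimes\F$.

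Let $\q$ lie above $B_1$. Since $\xi$ is trivial at $\q$, the localization of $(\beta,\beta')$ is proportional to that of $(u,u')$, once $\mu_p$ is identified with $\F_p$. Therefore $\beta$ is trivial at $\q$ and, as $p$ is odd, $(u',\beta')_\q=0$. The injectivity of $\Phi_1(u',\cdot)$ now shows that both $\beta$ and $\beta'$ lie in $V^T_B\otimes\F$.

At a prime above $A$ or $p$, the module $M$ is unramified. So every unramified class with values in $(\F e_1\oplus\F e_2)^*$ lifts to one with values in $M^*$. The local condition on $\xi$ then says that $\beta,\beta'$ have valuation $0$ mod $p$ there. Thus $\beta,\beta'\in V_B\otimes\F$, which proves \eqref{sel}.
\medskip

\noindent\emph{Conclusion.} Let $\rho$ be the dimension of $u\cup H^1(G,\F)+u'\cup H^1(G,\F)$. The classes $u,u'$ are independent, so the sequence $0\to\F\to M^*\to\F^2\to0$ gives
$$
\dim H^1(G,M^*)=3\dim H(B)-2-\rho.
$$
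The formula of Greenberg and Wiles (\cite{NSW}, Theorem 8.7.9) expresses the difference $\dim H^1(G,M^*)-\dim\Sel$ as
$$
h^0(L,M^*)-h^0(L,M(1))+\sum_{\q|B}h^0(L_\q,M(1))-\sum_{\q|\infty}h^0(L_\q,M^*),
$$
where $h^0=\dim_\F H^0$. This equals $1-2\delta+2|B|n-3r_L$, because $(u,u')$ is non-zero at each prime above $B$. With (F1) and \eqref{sel} we get
$$
\rho=|B|n-\delta+3\dim V_B-\dim\Sel\ge\dim H^2(X_B)\ge\dim H^2(G)\ge\rho.
$$
Hence $H^2(G)=H^2(X_B)\ne0$, and Proposition~\ref{cup} applies to the span of $u,u'$. Both $G$ and $X_B$ have no cohomology above degree $2$, so $B$ is aspherical.
\end{proof}

\section{Random Primes}
Fix $S_0$, $d$ and an integer $D\ge p$, and order the tame primes of $K$ by norm, breaking ties arbitrarily. Choose $S=\{q_1<\cdots<q_d\}$ uniformly in $\mathcal S_d(X)$, and let $\sigma_i$ be a Frobenius element at a Haar random place of $\bar K$ above $q_i$.

Let $F_i$ be the compositum of the Galois extensions of $K$ of degree at most $D$ which are $p$-extensions of $K(\mu_p)$ and are unramified outside $S_0$, $q_1,\ldots,q_{i-1}$ and $p\infty$. By class field theory its degree is bounded independently of $S$.

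\begin{proposition}\label{equi}
As $X\to\infty$, the law of $(q_i,\sigma_i)_{1\le i\le d}$ is at total variation distance $o(1)$ from a law under which $S\cap S_0=\emptyset$ and, for each $i$, the element $\sigma_i|_{F_i}$ is uniformly distributed on $\Gal(F_i/K(\mu_p))$ given all the earlier pairs.
\end{proposition}
\begin{proof}
Put $Nq_0=2$. By Landau's estimate, $|\mathcal S_d(X)|\asymp X(\log\log X)^{d-1}/\log X$. For fixed $\lambda$, the sum of $1/Nq$ over $x\le Nq\le x^\lambda$ is bounded independently of $x$, so the condition $Nq_i\le(Nq_{i-1})^\lambda$ removes a factor $\log\log X$ from this count. (For $i=d>1$, discard the sets with product at most $\sqrt X$; the condition then forces $Nq_{d-1}\ge X^{1/(2d\lambda)}$.) Therefore $\log Nq_i/\log Nq_{i-1}\to\infty$ in probability for each $i$. In particular $S\cap S_0=\emptyset$ with probability $1-o(1)$.

Given $q_1,\ldots,q_{i-1}$, the probability of a value of $q_i$ is proportional to the number of ways of completing $S$, which does not increase with $q_i$. So the law of $q_i$ is a mixture of uniform laws on intervals $(q_{i-1},q']$. Since $q'\ge q_i$ and the discriminant of $F_i$ is at most $(Nq_{i-1})^{O(1)}$, the ratio $\log Nq'/\log|{\rm disc}\,F_i|$ tends to infinity in probability.

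For fields of bounded degree, Theorem 1.1 of Thorner and Zaman \cite{TZ} gives the Chebotarev asymptotic up to $x$ uniformly as $\log x/\log|{\rm disc}\,F_i|\to\infty$, apart from a term of size ${\rm Li}(x^\beta)$ due to a possible simple real zero $\beta$ of $\zeta_{F_i}$. By Theorem 3 of Stark \cite{St}, such a $\beta$ is a zero of the zeta function of a subextension of $F_i/K$ of degree at most $2$. As $p$ is odd, this subextension lies in $K(\mu_p)$, so $\beta$ is bounded away from $1$. Thus the expected distance from the conditional law of $\sigma_i|_{F_i}$ to the uniform law is $o(1)$. Correcting these conditional laws successively proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{main1}}
We write $G_i$ for the terms of the lower $p$-central series of a pro-$p$-group $G$. If $G$ is infinite and finitely generated, then $|G/G_{m+1}|\ge p^m$.
\medskip

\noindent{\bf The constants.} All constants chosen here depend only on $K$ and $p$. Let $r=r_K$ and $a=2r+7$. If $A$ is a set of $a$ tame primes then, by (F1), the group $G=G_A(K)$ has $g$ generators and at most $g+r-1$ relations, where
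$$
r+7\le g\le g_0:=a+1+\dim V(K).
$$
By the Golod--Shafarevich theorem in Vinberg's form (cf.\ \cite{HMR}), a pro-$p$-group with $g$ generators and relators of Zassenhaus degrees $h_i$ is infinite if $1-g/2+\sum2^{-h_i}<0$. Hence:
\begin{enumerate}
\item[$(*)$] $G$ remains infinite if we kill one arbitrary element together with elements of degrees $h_i$ such that $\sum2^{-h_i}\le1/4$.
\end{enumerate}
Choose a power $\nu$ of $p$ with $2a\cdot2^{-\nu}\le1/8$. Put $\eps=1/(96\nu^2)$, and choose $\ell$ with $g_0p^{1-\ell}\le\eps/4$.

For each $s$, class field theory and Schreier's formula provide a number $\gamma(s)$ bounding both of the following:
\begin{enumerate}[{\rm(i)}]
\item the number of generators of $G_T(F)$, where $T$ consists of the primes above $p\infty$ and at most $a+s$ others, and $F=K(\mu_p,\sqrt[p]\alpha)$ with $\alpha\in V^T(K)$;
\item the number of relations of a subgroup of index at most $p$ in a pro-$p$-group with at most $g_0$ generators and $g_0+r+g_0\ell$ relations.
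\end{enumerate}
Let $\kappa(s)$ be the integer of Corollary~\ref{many} for $2\gamma(s)$ and $\eps/2$. Put
$$
k_0=\kappa(1),\quad k_1=k_0+1+\kappa(k_0+1),\quad k_2=p\,\kappa(k_1),\quad k=k_1+k_2+a.
$$
Choose $j$ with $(k+g_0\ell)2^{1-j}\le1/8$. Finally, choose $d_0$ such that $d_0-a\ge k|G/G_j|$ for every pro-$p$-group $G$ on at most $g_0$ generators.

Now fix $d\ge d_0$, the set $S_0$ and a large integer $m\ge j$. The words \emph{with high probability} will mean with probability $1-O(p^{-m})$, the implied constant being independent of $m$ and $X$. The Frobenius elements will be used only in fields whose degree is bounded independently of $S$, and we take $D$ larger than this bound. We work with the modified law of Proposition~\ref{equi}. It suffices to show that $S_0\cup S$ is aspherical with high probability, since we can then let $X$, and afterwards $m$, tend to infinity.
\medskip

\noindent{\bf The field $L$.} Condition on $A=\{q_1,\ldots,q_a\}$ and put $G=G_A(K)$. Condition next on the images of $\sigma_{a+1},\ldots,\sigma_d$ in $G/G_j$. At least $k$ of them coincide. Select $k$ such indices, let $B^*$ be the corresponding set of primes, and let $y_*\in G$ represent the common image.

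For each prime of $A$, take the $\nu$-th powers of a generator of inertia and of a Frobenius lift at one place above it. Let $R$ be the set of these $2a$ elements, and let $\bar G$ be the quotient of $G$ by $y_*$ and $R$. Then $\dim\bar G_{j-1}/\bar G_j\ge\ell$, since otherwise killing fewer than $\ell$ elements of $G_{j-1}$ would make $\bar G$ finite, contrary to $(*)$. Choose $z_1,\ldots,z_\ell\in G_{j-1}$ with independent images in $\bar G_{j-1}/\bar G_j$.

Let $G'$ be the quotient of $G$ in which the $z_i$ are made central. This requires at most $g_0\ell$ relators, all in $G_j$. Put $\Delta=G'/G'_{m+1}$, and let $K_\Delta\subset K'$ be the extensions of $K$ with groups $\Delta$ and $G'$. The group $\Delta$ maps onto $G/G_j$. The Frobenius elements $y_q\in\Delta$, for $q\in S\setminus A$, are independent, and each is uniform in a coset of $\Delta_j$.

For $C\subset B^*$ let $Y(C)$ be the normal subgroup of $\Delta$ generated by $R$ and the $y_q$ with $q\in C$. Since $y_*^{-1}y_q\in\Delta_j$, statement $(*)$ shows that $Y(C)$ has index at least $p^m$. So with high probability
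\begin{equation}\label{indep}
y_q\ne1\quad(q\in S\setminus A),\qquad y_q\notin Y(B^*\setminus\{q\})\quad(q\in B^*).
\end{equation}
We condition on values of all the $y_q$ satisfying \eqref{indep}. Given the earlier pairs, each $\sigma_i|_{F_i}$ with $i>a$ is now uniform in a coset of $\Gal(F_i/K_\Delta(\mu_p))$. Indeed, the later $y_q$ are independent of the first $i$ pairs, so conditioning on them has no effect.

Put $Y=Y(B^*)$ and $Q=\Delta/Y$, and let $L$ be the corresponding extension of $K$. Its degree $n$ is at least $p^m$, and the primes of $B^*$ split completely in it. As $Q$ maps onto $\bar G/\bar G_j$, the $z_i$ generate a subgroup of $Q$ of order at least $p^\ell$.
\medskip

\noindent{\bf The character $u$.} Let $B_1$ consist of the first $k_1$ primes of $B^*$. By \eqref{indep} and Nakayama's lemma, the $y_q$ with $q\in B^*\setminus B_1$ form a basis of $Y/Y(B_1)Y^p[Y,\Delta]$. The characters of this group are elements of $H(A)^Q$ which vanish locally above $B_1$.

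The inertia groups above a prime of $A$ meet $Y$ in conjugate cyclic subgroups. So being unramified imposes at most $a$ linear conditions on these characters, leaving a space of dimension at least $k_2$. Such a space contains a character $u$ with $u(y_q)\ne0$ for at least $k_2$ primes $q\in B^*\setminus B_1$. Let $B_2$ consist of $k_2$ of them. This gives hypothesis (a) of Theorem~\ref{crit}. The indices of the primes in $B_1$ and $B_2$ depend only on the data on which we have conditioned.

\begin{lemma}\label{control}
Let $C$ be a set of $\kappa(s)$ primes of $B^*$ with given indices. Let $T$ consist of $A$, the primes above $p\infty$, and at most $s$ further primes, each of which is either a given prime of $S_0$ or a prime of $S$ with a given index preceding those of $C$. Then $C$ controls $T$ with high probability.
\end{lemma}
\begin{proof}
Condition on all pairs preceding $C$. The number of classes $\alpha\in V^T(K)$ is bounded, so we may fix one. Put $F=K(\mu_p,\sqrt[p]\alpha)$ and $E=LF$. The group $Q_F=\Gal(E/F)$ has order $n$ or $n/p$. It acts on $P=H^1(\Gamma_E)^*$, and $\dim P\le\gamma(s)|Q_F|$ by (i).

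The group $\Gal(K'F/F)$ has index at most $p$ in $G'$. By (i) and (ii), the kernel of $G_T(F)\to\Gal(K'F/F)$ is normally generated by at most $2\gamma(s)$ elements. Its image $P_0$ in $P$ is therefore a submodule with at most $2\gamma(s)$ generators.

The quotient $P/P_0$ is the Frattini quotient of $U=\Gal(K'F/E)$, a normal subgroup of index at most $pn$ in $G'$. Let $Z$ be the central subgroup generated by the $z_i$. Then $UZ$ has index at most $np^{1-\ell}$, so $U/(U\cap Z)\cong UZ/Z$ needs at most $g_0np^{1-\ell}$ generators. Since $U\cap Z$ needs at most $\ell$, we get, for $m$ large,
$$
\dim P/P_0\le g_0np^{1-\ell}+\ell\le\eps n/2.
$$

Suppose that the primes of $C$ split completely in $F$. Given this event, their Frobenius elements have independent images in $P$. The laws of these images are invariant under translation by $P_0$, because $K_\Delta\subset K'$. The same holds after conjugating each Frobenius by a fixed lift of an element of $\Gal(F/K)$, and a bounded number of such conjugations accounts for all choices of primes of $F$ above $C$. By Corollary~\ref{many}, with high probability, for every such choice the quotient of $P$ by the submodule generated by the Frobenius elements has dimension at most $\eps n$. Its dual is the space in the definition of control.
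\end{proof}

\noindent{\bf The remaining hypotheses.} Lemma~\ref{control}, applied to the subsets of $B_2$ with $\kappa(k_1)$ elements, gives (d) with high probability. Write $B_1=C_0\cup\{q_*\}\cup C_1$ in increasing order, with $|C_0|=k_0$, and put $B'=C_0\cup\{q_*\}$. Let $T_0$ consist of $A$ and the primes above $p\infty$. By Lemma~\ref{control}, with high probability
\begin{equation}\label{small}
\dim V^{T_0}_{C_0}\le\eps n,\qquad
\dim V^{\{\mathfrak l\}}_{C_0}\le\eps n\quad(\mathfrak l\in S_0),\qquad
\dim V^{B'}_{C_1}\le\eps n.
\end{equation}
The first inequality gives (b). For (c) there are three cases.

If $q\in B'$, then by (F4) and the last inequality the localization of $H(B_1)$ above $q$ has cokernel of dimension at most $\eps n$. The rank in (c) is then at least $(1-\eps)n$ for every $z$.

If $q\in C_1\cup\{q_*\}$ and $z$ is a unit which is not a $p$-th power, then by (F4) every linear relation among the $n$ functionals $(\cdot,z)_\q$ on $H(C_0\cup\{q\})$ comes from an element of $V_{C_0}$. The rank is again at least $(1-\eps)n$. In particular, a generator $e$ of an inertia group above $q_*$ spans a submodule of $H(B')^*$ of dimension at least $n/2$.

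Finally, let $q\in C_1\cup B_2$ and let $z$ have valuation prime to $p$. On $H(B')$, the rank in (c) is the dimension of the submodule of $H(B')^*$ generated by a Frobenius above $q$. The law of this Frobenius is invariant under translation by $\F_p[Q]e$, since $K_\Delta(\mu_p)$ is unramified at $q_*$. By Lemma~\ref{one} with $\eta=1/2$, the rank is at least $n/16$ with high probability.
\medskip

\noindent{\bf Descent to $K$.} By Theorem~\ref{crit}, with high probability $B=B_1\cup B_2$ is aspherical over $L$. We claim that no prime of $L$ above $A$ splits completely in $L_B(p)$, and that no prime of $S_0$ splits completely in $L_B(p)/K$.

Otherwise, as $L_B(p)/K$ is Galois, there is $\mathfrak l\in A\cup S_0$ such that all primes of the set $\Sigma'$ above $\mathfrak l$ split completely in $L_B(p)/L$, and $|\Sigma'|\ge n/\nu^2>\eps n$. Here we use that $R$ is trivial in $Q$, so that the decomposition groups at $A$ have order at most $\nu^2$. The image of $H(B\cup\Sigma')$ in $\bigoplus_{\q\in\Sigma'}H^1(L_\q)$ then meets the unramified subspace trivially. By (F4), $\dim V^{\Sigma'}_B\ge|\Sigma'|$, contrary to \eqref{small}.

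By (F3), the set $A\cup B$ is aspherical over $L$, and by (F2) it is aspherical over $K$. The field $K_{A\cup B}(p)$ contains $K_\Delta$ and $L_B(p)$. By \eqref{indep} and the claim, none of the remaining primes of $S_0\cup S$ splits completely in it. A second application of (F3) shows that $S_0\cup S$ is aspherical. Its Galois group has cohomological dimension $2$ by (F1). \qed

\section{Proof of Theorem~\ref{main2} and an Example}
By Theorems 2 and 3 of \cite{S1}, the group of an aspherical set is a duality group of dimension $2$, and its field realizes the maximal $p$-extension at each prime of the set. So the first assertion follows from Theorem~\ref{main1}.

The prime $q_i$ and all its predecessors are mutually $p$-th power residues exactly when, for each $h<i$, the prime $q_i$ splits completely in $\Q(\mu_p,\sqrt[p]{q_h})$ and in the subfield of degree $p$ of $\Q(\mu_{q_h})$. The compositum of these fields has degree $p^{2(i-1)}$ over $\Q(\mu_p)$. By Proposition~\ref{equi}, the sets satisfying all these conditions have density $p^{-d(d-1)}$. This is positive, so the first assertion holds for almost all of them.

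In Koch's presentation \cite{Ko}, the relators of $G_S(\Q)$ are $x_i^{q_i-1}[x_i^{-1},y_i^{-1}]$, where $x_i$ generates inertia and $y_i$ is a Frobenius lift. For the sets in question the $y_i$ can be taken in the Frattini subgroup. As $p$ is odd, all relators then have Zassenhaus degree at least $3$, so the cup-product is zero. \qed
\medskip

\noindent{\bf Example.} Some lower bound on $d$ is necessary. Let $K=\Q$ and $S=\{q_1,q_2\}$. Outside a family of density $p^{-2}$, one of the two linking numbers is non-zero. Koch's presentation then shows that $G_S(\Q)$ is powerful on two generators, hence metacyclic. Its open subgroups have finite abelianization by class field theory, so it is finite.

\end{document}
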